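# Sparsifying set systems, codes and matroids without logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weighted set system of chain length $r$ has a $(1\pm\varepsilon)$-sparsifier of size $O(r/\varepsilon^2)$. Chain length is also a lower bound, so for fixed $\varepsilon$ this determines the weighted sparsifiability of every set system, and hence of every constraint satisfaction problem (CSP), up to a constant factor. It gives linear-size sparsifiers for all matroids, for linear codes over any field, and for all multiway cuts of a hypergraph. We also find the optimal bound for unweighted systems in terms of non-redundancy.

## 1. Introduction

Let $\mathcal F\subset\mathbb R_+^m$, $\omega\in\mathbb R_+^m$ and $0<\varepsilon\le 1/2$. An *$\varepsilon$-sparsifier* of $(\mathcal F,\omega)$ is a vector $w\in\mathbb R_+^m$ with $\operatorname{supp}w\subset\operatorname{supp}\omega$ and
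$$|\langle w,f\rangle-\langle\omega,f\rangle|\le\varepsilon\langle\omega,f\rangle\qquad\text{for all }f\in\mathcal F .$$
Its *size* is $|\operatorname{supp}w|$. If $\omega$ is not mentioned, it is the all-ones vector $\mathbf 1$. The letters $c,C$ denote positive absolute constants whose values may change.

A *set system* is a family $\mathcal F\subset\{0,1\}^m$. Examples are the cuts of a graph, the supports of the words of a code, and the sets of constraints of a CSP satisfied by the various assignments.

The *chain length* $\mathrm{CL}(\mathcal F)$ is the largest $r$ for which there are $f^1,\dots,f^r\in\mathcal F$ and coordinates $i_1,\dots,i_r$ with
$$f^a_{i_a}=1,\qquad f^a_{i_b}=0\quad(b>a).\tag{1}$$
The *non-redundancy* $\mathrm{NRD}(\mathcal F)$ is defined in the same way, with $b\ne a$ in place of $b>a$.

### Previous results

Brakensiek and Guruswami [BG] proved that every set system has sparsifiers of size $O(\mathrm{CL}\cdot\log^6m/\varepsilon^2)$, and of size $O(\mathrm{NRD}\cdot\log^6m/\varepsilon^2)$ in the unweighted case. They also showed that $\mathrm{CL}$ is a lower bound for the worst weights. Brakensiek, Guruswami and Putterman [BGP] improved the weighted bound to $\mathrm{CL}\cdot\operatorname{polylog}(\mathrm{CL}/\varepsilon)/\varepsilon^2$.

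More was known in the following cases.

- Graph cuts admit size $O(n/\varepsilon^2)$, by Batson, Spielman and Srivastava [BSS]. Reis and Rothvoss [RR] extended this to $n$-dimensional subspaces of $\ell_1$. For subspaces of $L_p$, see [DK, PT].
- Matroids of rank $r$ admit size $O(r\log m/\varepsilon^2)$, by Quanrud [Q].
- Hypergraphs on $n$ vertices admit size $O(n\log n/\varepsilon^2)$, for two-way cuts [CKN] and for multiway cuts [Q].
- For linear codes of dimension $k$ over $\mathbb F_q$, the Cayley graph theorem of Basu, Kothari, Meka and Tudose [BKMT] gives $O(k\log q/\varepsilon^2)$, improving [KPS].

This left open whether general set systems need any logarithmic factor.

### New results

**Theorem 1.** For every set system $\mathcal F$ and every $\omega$, the pair $(\mathcal F,\omega)$ has an $\varepsilon$-sparsifier of size at most $C\,\mathrm{CL}(\mathcal F)/\varepsilon^2$.

For every $\mathcal F$, some $\omega$ requires size $\mathrm{CL}(\mathcal F)$; we recall the proof in Section 4. The factor $\varepsilon^{-2}$ is necessary already for graph cuts [AKW].

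**Theorem 2.** Every set system $\mathcal F\subset\{0,1\}^m$ with $\mathrm{NRD}(\mathcal F)=r\ge1$ has an $\varepsilon$-sparsifier of size at most $Cr\log(2m/r)/\varepsilon^2$. For all $1\le r\le m$, some such system requires size $cr\log(2m/r)$.

Theorem 1 is a special case of a statement about real-valued families. The *tropical rank* of $\mathcal F\subset\mathbb R_+^m$ (see [DSS]) is the largest $r$ for which there are $f^1,\dots,f^r\in\mathcal F$ and $i_1,\dots,i_r$ such that $\prod_af^a_{i_a}$ is positive and strictly exceeds $\prod_af^a_{i_{\pi(a)}}$ for every permutation $\pi\neq\mathrm{id}$.

**Theorem 3.** If $\mathcal F\subset\mathbb R_+^m$ has tropical rank $r$, then for every $\omega$ the pair $(\mathcal F,\omega)$ has an $\varepsilon$-sparsifier of size at most $Cr/\varepsilon^2$.

**Corollary 4.** For arbitrary input weights, there are $\varepsilon$-sparsifiers of the following sizes.

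(a) $O(r/\varepsilon^2)$ for the quotients (complements of flats) of a matroid of rank $r$.

(b) $O(k/\varepsilon^2)$ for the Hamming weights of a $k$-dimensional linear code over any field. More generally, the size is $O(\ell/\varepsilon^2)$ for a subgroup of a product of groups whose subgroup chains have length at most $\ell$.

(c) $O(n/\varepsilon^2)$ for all multiway cuts of an $n$-vertex hypergraph. Here a partition of the vertices cuts an edge if the edge lies in no single part.

(d) $O(n^2/\varepsilon^2)$ for the energy $\sum_e\omega_e\max_{a\in T_e,\,b\in H_e}(x_a-x_b)_+^2$, $x\in\mathbb R^n$, of a directed hypergraph.

The method also applies to seminorms. For these, Jambulapati, Lee, Liu and Sidford [JLLS] obtained size $O(\varepsilon^{-2}n\log(n/\varepsilon)\log^{5/2}n)$. They treated $p$-th powers under a uniform smoothness assumption.

**Theorem 5.** (a) Every sum $\sum_iN_i(x)$ of seminorms on $\mathbb R^n$ has an $\varepsilon$-sparsifier of size at most $Cn/\varepsilon^2$.

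(b) For every $p>1$ and all large $n$, some sum $\sum_iN_i(x)^p$ of powers of seminorms on $\mathbb R^n$ requires size $c_pn^{(p+1)/2}$.

I recall, but could not confirm, a 2026 announcement of 5(a) by Basu, Brakensiek, Chen, Putterman, Reis and Zhang. I therefore claim no priority for 5(a), or for the parts of Corollary 4 that it readily implies, namely (d) and the two-way case of (c). To my knowledge the remaining statements are new.

### Method

The plan resembles that of Guédon, Mendelson, Pajor and Tomczak-Jaegermann [GMPT]. To select a proportional subset of an orthonormal system, they estimate entropy on the dual side (their Lemma 1). There the relevant set is a convex hull, so the Maurey–Carl empirical method applies. A duality theorem then transfers the estimate back.

We also work on the dual side, with volume in place of covering numbers, and we do not need their majorizing measure. The usual empirical method pays a logarithm to name each sampled point, which is the source of the $\sqrt{\log m}$ in their lemma. Our main new step is to record only the *union* of the sampled sets. The expectation of this union is an explicit smooth function of the point being represented, and the possible unions form a class of small VC dimension.

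Repeated fractional partial colouring is used as in [RR]. The use of a random linear objective goes back to Eldan and Singh [ES]. The link between non-redundancy and the VC dimension of unions appears in [BG].

## 2. Standard tools

For a compact convex set $K\subset\mathbb R^k$, write $|K|$ for its volume and $h_K$ for its support function. Let $g$ be a standard Gaussian vector in $\mathbb R^k$. See [AGM] for (T1), (T2), (T4) and (T5), and [V, Chapter 8] for (T3).

- **(T1) Rogers–Shephard.** $|K-K|\le4^k|K|$.
- **(T2) Urysohn.** $|K|^{1/k}\le C\,\mathbb E h_K(g)/k$.
- **(T3) Dudley.** If $\mathcal U\subset2^{[k]}$ has VC dimension at most $D$, where $D\ge1$, then $\mathbb E\max_{U\in\mathcal U}\sum_{i\in U}g_i\le C\sqrt{Dk}$.
- **(T4) Blaschke–Santaló.** If $K$ has nonempty interior and centroid $z_0$, then $|K|\,|(K-z_0)^\circ|\le|B_2^k|^2\le(2\pi e/k)^k$.
- **(T5) Prékopa.** Marginals of log-concave functions are log-concave.

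The last two are used only for Theorem 5(a).

It suffices to prove the upper bounds for finite families. Indeed, delete the coordinates on which all of $\mathcal F$ vanishes. Choose a finite $\mathcal F_0\subset\mathcal F$ that has, at each remaining coordinate, a member positive there. For finite $\mathcal F'$ with $\mathcal F_0\subset\mathcal F'\subset\mathcal F$, the $\varepsilon$-sparsifiers of $\mathcal F'$ of size at most $M$ form a compact set. If all these sets are nonempty, they have the finite intersection property, and a common point sparsifies $\mathcal F$.

From now on $\mathcal F$ is finite, and $\operatorname{cone}\mathcal F$ is the set of its nonnegative linear combinations.

## 3. From volume to sparsifiers

For $u\in\mathbb R_+^m$ and nonempty $I\subset\operatorname{supp}u$, define the polytope
$$Z(u,I)=\{(u_i\zeta_i)_{i\in I}:\ \zeta\in\operatorname{cone}\mathcal F,\ \langle u,\zeta\rangle\le|I|\}\subset\mathbb R^I .$$

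**Proposition 6.** Let $d\ge1$. Suppose that
$$|Z(u,I)|\le(d/k)^{k/2},\qquad k=|I|,\tag{2}$$
for every $\frac12$-sparsifier $u$ of $\mathcal F$ and every nonempty $I\subset\operatorname{supp}u$. Then $\mathcal F$ has an $\varepsilon$-sparsifier of size at most $360^2d/\varepsilon^2$.

*Proof.* Let $u$ be a $\frac12$-sparsifier with support $S$ of size $t\ge1$. Put $\delta=24\sqrt{d/t}$ and consider the symmetric polytope
$$P=\Big\{s\in[-1,1]^S:\ \Big|\sum_{i\in S}s_iu_if_i\Big|\le\delta\langle u,f\rangle\ \text{ for all }f\in\mathcal F\Big\}.$$
We claim that some $s\in P$ has at least $t/2$ coordinates equal to $\pm1$.

Suppose not. Given $a\in[-1,1]^S$, let $s$ maximize $\langle a,s\rangle$ on $P$. The set $I=\{i:|s_i|<1\}$ has size $k>t/2$.

By linear programming duality, $a$ is a nonnegative combination of the outer normals of the constraints that are tight at $s$. Thus
$$a_i=u_i\zeta_i^+-u_i\zeta_i^-+b_i\qquad(i\in S),$$
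where $\zeta^\pm\in\operatorname{cone}\mathcal F$ and $b$ vanishes on $I$. Since the constraints used are tight,
$$\delta\langle u,\zeta^+\rangle+\delta\langle u,\zeta^-\rangle+\|b\|_1=\langle a,s\rangle\le t<2k .$$
It follows that
$$(a_i)_{i\in I}\in\tfrac2\delta\big(Z(u,I)-Z(u,I)\big).\tag{3}$$

Now fix any $I\subset S$ with $k=|I|>t/2$, and take $a$ uniformly in $[-1,1]^S$. By (T1) and (2), the probability of (3) is at most
$$2^{-k}\Big(\frac8\delta\Big)^k\Big(\frac dk\Big)^{k/2}\le\Big(\frac{4\sqrt2}{24}\Big)^k<4^{-k}<2^{-t}.$$
There are at most $2^t$ sets $I$. Hence some $a$ satisfies (3) for none of them. This contradiction proves the claim.

Replacing $s$ by $-s$ if necessary, we may assume that at least $t/4$ coordinates of $s$ equal $-1$. The weights $u_i'=u_i(1+s_i)$ are nonnegative and have support of size at most $3t/4$. They satisfy
$$|\langle u',f\rangle-\langle u,f\rangle|\le\delta\langle u,f\rangle\qquad(f\in\mathcal F).$$

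Start from $u=\mathbf 1$, and repeat this step while the support has size greater than $M=360^2d/\varepsilon^2$. The sizes decrease geometrically, so at any stage the errors $\delta_j$ incurred so far satisfy
$$\sum_j\delta_j\le\frac{24\sqrt{d/M}}{1-\sqrt{3/4}}\le\frac\varepsilon2 .$$
Therefore $\prod(1+\delta_j)\le1+\varepsilon$ and $\prod(1-\delta_j)\ge1-\varepsilon$. Every intermediate vector is an $\varepsilon$-sparsifier, so (2) is available at every step. The final vector has size at most $M$. ∎

## 4. The volume estimate and Theorems 1–3

Let $I\subset[m]$ and $v\in(0,\infty)^I$. Call $T\subset I$ *$v$-isolated* if for each $i\in T$ there is $f\in\mathcal F$ with
$$f_i>0\quad\text{and}\quad v_if_i>v_jf_j\ \text{ for all }j\in T\setminus\{i\}.$$

**Lemma 7.** Let $k=|I|\ge1$ and $D\ge1$. Suppose that every $v$-isolated set has size at most $D$. Then
$$Y=\Big\{(v_i\zeta_i)_{i\in I}:\ \zeta\in\operatorname{cone}\mathcal F,\ \sum_{i\in I}v_i\zeta_i\le k\Big\}$$
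has volume at most $(CD/k)^{k/2}$.

*Proof.* Let $\mathcal U$ consist of all unions, including the empty union, of the level sets
$$\{i\in I:v_if_i>\tau\},\qquad f\in\mathcal F,\ \tau>0 .$$
Suppose $\mathcal U$ shatters $T$. Each singleton of $T$ is then the trace on $T$ of a union of level sets, and hence the trace of a single level set. So $T$ is $v$-isolated, and $\mathcal U$ has VC dimension at most $D$. By (T2) and (T3), the polytope $Q=\operatorname{conv}\{\mathbf 1_U:U\in\mathcal U\}$ satisfies
$$|Q|\le(CD/k)^{k/2}.$$

Take $z\in Y$ and write $z_i=\sum_{f\in\mathcal F}\lambda_fv_if_i$ with $\lambda_f\ge0$. Let $(E_f)_{f\in\mathcal F}$ be independent exponential variables of mean one. The random set
$$U=\bigcup_{f\in\mathcal F}\{i\in I:\lambda_fv_if_i>E_f\}$$
belongs to $\mathcal U$ almost surely, and
$$\mathbb P(i\notin U)=\prod_fe^{-\lambda_fv_if_i}=e^{-z_i}.$$
Consequently
$$\theta(z):=(1-e^{-z_i})_{i\in I}=\mathbb E\,\mathbf 1_U\in Q .$$

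The map $\theta$ is smooth and injective. Its Jacobian is $e^{-\sum_iz_i}$, which is at least $e^{-k}$ on $Y$. Hence $|Y|\le e^k|\theta(Y)|\le e^k|Q|$. ∎

**Proof of Theorem 3.** Tropical rank does not increase on passing to a subfamily, deleting coordinates, or multiplying coordinates by positive numbers. We may therefore absorb $\omega$ into $\mathcal F$ and assume $\omega=\mathbf 1$. The case $r=0$ is trivial.

Let $\{i_1,\dots,i_t\}$ be $v$-isolated, with witnesses $f^1,\dots,f^t$. For each permutation $\pi\ne\mathrm{id}$,
$$\prod_av_{i_a}f^a_{i_a}>\prod_av_{i_{\pi(a)}}f^a_{i_{\pi(a)}},$$
and the left side is positive. The factors $v_i$ cancel, so $t\le r$.

Apply Lemma 7 with $v=u|_I$ and $D=r$. Since $Z(u,I)\subset Y$, condition (2) holds with $d=Cr$. Proposition 6 completes the proof. ∎

**Proof of Theorem 1.** We show that the tropical rank of a set system is at most its chain length. Let $f^a,i_a$, for $a\le r$, witness tropical rank $r$. Then $f^a_{i_a}=1$ for all $a$.

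Draw an arc $a\to b$ whenever $a\ne b$ and $f^a_{i_b}=1$. A directed cycle would give a permutation $\pi\ne\mathrm{id}$ with product $1$, which is impossible. So the digraph is acyclic, and we can renumber the indices so that every arc goes to a smaller index. This gives (1), and Theorem 3 applies. ∎

For completeness, here is the matching lower bound of [BG]. Given (1), put $\omega_{i_a}=10^a$ and $\omega_i=0$ elsewhere. Any $\frac12$-sparsifier $w$ satisfies $w_{i_a}\le\langle w,f^a\rangle\le2\cdot10^a$ for all $a$. If $w_{i_a}=0$, then
$$\langle w,f^a\rangle\le2\sum_{b<a}10^b<\tfrac12\,10^a\le\tfrac12\langle\omega,f^a\rangle,$$
a contradiction. So all $r$ coordinates must be kept.

**Proof of Theorem 2.** Add $\mathbf 1$ to $\mathcal F$. Since $r\ge1$, this does not change the non-redundancy. Let $u$ be a $\frac12$-sparsifier. Then
$$\sum_iu_i\le\tfrac32m,\qquad\langle\mathbf 1,\zeta\rangle\le2\langle u,\zeta\rangle\quad(\zeta\in\operatorname{cone}\mathcal F).$$

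Fix a nonempty $I\subset\operatorname{supp}u$. For $i\in I$, let $v_i$ be the least power of $2$ that is at least $\max(u_i,1)$. Then $u_i\le v_i\le2u_i+1$, so
$$\sum_{i\in I}v_i\zeta_i\le4\langle u,\zeta\rangle\qquad(\zeta\in\operatorname{cone}\mathcal F).$$
Thus $Z(u,I)$ lies in the image of $4Y$ under the diagonal map with entries $u_i/v_i\le1$. In particular, $|Z(u,I)|\le4^k|Y|$.

Let $T$ be $v$-isolated. At most $3r/2$ of its elements have $u_i>m/r$. On the other elements, $v_i$ takes at most $1+\log_2(2m/r)$ values.

Consider a subset of $T$ on which $v$ is constant. The witness for an element $i$ of this subset equals $1$ at $i$ and $0$ at its other elements. So the subset has size at most $r$. Hence $|T|\le Cr\log(2m/r)$, and Lemma 7 and Proposition 6 give the upper bound.

For the lower bound, take $r$ disjoint ordered blocks of length $L=\lfloor m/r\rfloor$. Let $\mathcal F$ consist of the initial segments of the individual blocks. Its non-redundancy is $r$.

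A $\frac12$-sparsifier must keep the first element of each block. It must also keep an element with position in $(4^{j-1},4^j]$ whenever $4\le4^j\le L$, because $\frac32\,4^{j-1}<\frac12\,4^j$. Its size is therefore at least $r(1+\lfloor\log_4L\rfloor)\ge cr\log(2m/r)$. ∎

## 5. Proof of Corollary 4

For (a)–(c), we bound the length $t$ of a system as in (1) and apply Theorem 1.

(a) The flat complementary to $f^a$ contains $i_{a+1},\dots,i_t$ but not $i_a$. Hence $\{i_1,\dots,i_t\}$ is independent, and $t\le r$.

(b) Let $G_a$ be the subgroup of codewords that are trivial at $i_{a+1},\dots,i_t$. The codeword with support $f^a$ lies in $G_a\setminus G_{a-1}$. So $G_0\subsetneq\dots\subsetneq G_t$ and $t\le\ell$. For a linear code these groups are subspaces, so $t\le k$.

(c) Insert the edges in the order $i_t,\dots,i_1$. The $a$-th partition cuts $i_a$ and cuts none of the edges inserted before it. Each insertion therefore reduces the number of connected components, so $t\le n-1$.

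(d) More generally, suppose that $f_i(x)=\max_{j\le D}c_{ij}\phi_j(x)$, where $c_{ij}\ge0$ and the $\phi_j$ are arbitrary nonnegative functions. Consider a square matrix $(f_{i_b}(x_a))$ of order greater than $D$. Two of its diagonal entries, say those indexed by $a$ and $b$, attain their maxima at the same $j$. Then
$$f_{i_b}(x_a)f_{i_a}(x_b)\ge c_{i_bj}\phi_j(x_a)\,c_{i_aj}\phi_j(x_b)=f_{i_a}(x_a)f_{i_b}(x_b).$$
So a transposition does at least as well as the identity, and the tropical rank is at most $D$. Apply Theorem 3 with the at most $n^2$ functions $(x_a-x_b)_+^2$ as the $\phi_j$. ∎

## 6. Seminorms

### Proof of Theorem 5(a)

We verify (2) with $d=16\pi en$. Restrict to $I$, absorb $u_i$ into $N_i$, and write $N(x)=(N_i(x))_{i\in I}\in\mathbb R^k$.

Among the finitely many points $x$ that define $\mathcal F$, take those with $N(x)\ne0$ and rescale them so that $\sum_iN_i(x)=n$. Add $0$, a small multiple of a basis of $\mathbb R^n$, and all negatives. This gives a finite symmetric spanning set $X$ such that $K=\operatorname{conv}N(X)$ satisfies
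$$\tfrac nkZ(u,I)\subset K\subset\Big\{z\in\mathbb R_+^k:\sum_iz_i\le n\Big\}.$$
We may assume that $K$ has nonempty interior.

Put $\beta=\log|X|$. For $w\in\mathbb R^k$ and $y\in\mathbb R^n$, define
$$H(w,y)=\frac1\beta\log\sum_{x\in X}e^{\beta(\langle w,N(x)\rangle+\langle y,x\rangle)},\qquad G(w)=\int_{\mathbb R^n}e^{-H(w,y)}dy,\qquad\Phi=-\log G .$$
The function $H$ is jointly convex and grows linearly in $y$. Each of its derivatives of positive order is bounded. This justifies the differentiations and integrations by parts below. By (T5), $\Phi$ is convex.

Let $\mathbb E_\pi$ denote expectation over independent $x,x'\in X$, each chosen with probability proportional to its summand in $H$. Then $\nabla_wH=\mathbb E_\pi N(x)$ and $\nabla_yH=\mathbb E_\pi x$. So $\nabla\Phi(w)$ is the average of $\mathbb E_\pi N(x)$ against the density $e^{-H}/G$, and in particular $\nabla\Phi(w)\in K$.

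**Step 1: $\partial_i^2\Phi\le(\partial_i\Phi)^2$.** This is equivalent to $\partial_i^2G\ge0$, an analogue of the separate convexity in [RR].

By Hahn–Banach, choose vectors $J(x)$ with $\langle J(x),x\rangle=N_i(x)^2$ and $\langle J(x),x'\rangle\le N_i(x)N_i(x')$ for all $x'$. Then
$$\begin{aligned}\partial_{w_i}^2H&=\tfrac\beta2\,\mathbb E_\pi\big(N_i(x)-N_i(x')\big)^2\\&\le\tfrac\beta2\,\mathbb E_\pi\langle J(x)-J(x'),x-x'\rangle=\operatorname{div}_y\mathbb E_\pi J(x).\end{aligned}$$
Integration by parts gives
$$\int(\partial_{w_i}^2H)\,e^{-H}dy\le\int\mathbb E_\pi\langle J(x),x'\rangle\,e^{-H}dy\le\int(\partial_{w_i}H)^2e^{-H}dy .$$
This says exactly that $\partial_i^2G\ge0$.

By Hadamard's inequality and the arithmetic–geometric mean inequality,
$$0\le\det\nabla^2\Phi\le\prod_i(\partial_i\Phi)^2\le(n/k)^{2k}.\tag{4}$$

**Step 2: a bound on the duality gap.** Since $X$ is symmetric and $N$ is even, $H(w,y)\ge h_K(w)$. The Shannon entropy of a distribution on $X$ is at most $\beta$, so
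$$H\le\langle w,\nabla_wH\rangle+\langle y,\nabla_yH\rangle+1 .$$
Average against $e^{-H}/G$. The middle term averages to $n$, by integration by parts. Hence
$$h_K(w)\le\langle w,\nabla\Phi(w)\rangle+n+1 .\tag{5}$$

**Step 3: volume.** Let $z_0$ be the centroid of $K$, and let $z\in\frac12(z_0+K)$. Since $z$ is interior to $K$, (5) shows that $\langle w,\nabla\Phi(w)-z\rangle>0$ for all large $|w|$. The minimum of $\Phi(w)-\langle w,z\rangle$ on a large ball is therefore attained at an interior point $w$, where $\nabla\Phi(w)=z$.

At this point, (5) gives
$$h_K(w)\le\tfrac12\langle w,z_0\rangle+\tfrac12h_K(w)+n+1 .$$
Thus $w\in4n(K-z_0)^\circ$. We have shown that the image of $4n(K-z_0)^\circ$ under $\nabla\Phi$ contains $\frac12(z_0+K)$. By (4) and (T4),
$$2^{-k}|K|\le(n/k)^{2k}(4n)^k\,\frac{(2\pi e/k)^k}{|K|}.$$
Therefore $|Z(u,I)|\le(k/n)^k|K|\le(16\pi en/k)^{k/2}$, and Proposition 6 applies. ∎

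### Proof of Theorem 5(b)

Choose a prime $q\in[\sqrt n/2,\sqrt n]$ and index $q^2$ of the coordinates by $\mathbb F_q^2$. Put
$$\eta=1/20,\qquad B=\lfloor\eta(q/p)^p\rfloor,\qquad\ell=\lfloor q/1200\rfloor .$$
Let $S_1,\dots,S_B$ be the graphs of distinct polynomials of degree less than $\lceil p\rceil$. Each has $q$ points, and any two share at most $p$ points.

By Hoeffding's inequality and a union bound, there are vectors $\sigma_A\in\{\pm1\}^q$, indexed by $A\subset[\ell]$, with $|\langle\sigma_A,\sigma_{A'}\rangle|\le\eta q$ for $A\ne A'$. Let $x_{b,A}$ be $\sigma_A$ placed on $S_b$. For $b\le B$ and $i\le\ell$, define
$$N_{b,i}(x)=q^{-1}\max_{A\ni i}|\langle x_{b,A},x\rangle| .$$
The value $N_{b',i}(x_{b,A})^p$ is:

- equal to $1$ if $b'=b$ and $i\in A$;
- at most $\eta$ if $b'=b$ and $i\notin A$;
- at most $(p/q)^p\le\eta/B$ if $b'\ne b$.

Let $w$ be a $\frac12$-sparsifier of $\sum_{b,i}N_{b,i}^p$. Testing at $x_{b,[\ell]}$ gives $\sum_iw_{b,i}\le\frac32(1+\eta)\ell\le2\ell$ for every $b$.

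Now fix $b$ and test at $x_{b,A}$ with $A=\{i:w_{b,i}=0\}$. The original sum is at least $|A|$, and the reweighted sum is at most $4\eta\ell$. So $|A|\le8\eta\ell<\ell/2$. The size of $w$ is therefore at least $B\ell/2\ge c_pn^{(p+1)/2}$. ∎

**Limitations.** These are existence results. We do not claim efficient algorithms for implicitly given families. They also do not decide whether undirected hypergraphs have *spectral* sparsifiers of linear size (see [LZ]). By Theorem 5(b), such a bound cannot hold for all sums of squared seminorms.
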